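\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\h}{\mathbf{H}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ol}{\overline}
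\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title{Removability of $\SLE_4$ for continuous functions of bounded variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $\kappa\in(0,4]$, including the critical value $\kappa=4$, the range of an $\SLE_\kappa$ curve is a.s.\ removable for continuous functions of bounded variation, and hence for continuous $W^{1,p}$ functions for every $p\geq 1$. This strengthens, and gives a new proof of, the conformal removability of $\SLE_4$ due to Kavvadias, Miller, and Schoug, which corresponds to $p=2$. The result is optimal: it fails if the derivative is only assumed to be in weak $L^1$. We also show that for $\kappa\in(16/3,8)$ the range is not $W^{1,p}$-removable when $1\leq p<3\kappa/8-1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
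\label{sec:intro}

Schramm's $\SLE_\kappa$ curves \cite{Sch} are the conformally invariant random curves which describe critical interfaces in two dimensions. They are simple exactly when $\kappa\leq4$ \cite{RS}, and for $\kappa<8$ they have dimension $1+\kappa/8$ \cite{Bef}. The simple curves also appear as the seams produced by conformally welding two Liouville quantum gravity surfaces; see \cite{She} for $\kappa<4$ and \cite{HP} for $\kappa=4$. Such a welding is unique if the seam is \emph{conformally removable}, that is, if a homeomorphism of $\C$ which is conformal off the seam must be conformal everywhere.

Conformal removability belongs to a scale of properties indexed by the integrability of the derivative. Let $X\subseteq\C$ be closed with zero area. For $p\in[1,\infty]$, we say that $X$ is \emph{$W^{1,p}$-removable} if for every open $U\subseteq\C$, each continuous $f\colon U\to\R$ which belongs to $W^{1,p}(U\setminus X)$ belongs to $W^{1,p}(U)$. We say that $X$ is \emph{$\BV$-removable} if for every open $U$ and continuous $f\colon U\to\R$,
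\[ |Df|(U\setminus X)<\infty \quad\text{implies}\quad |Df|(U)=|Df|(U\setminus X), \]
where $|Df|$ denotes total variation. These properties get stronger as $p$ decreases, and $\BV$-removability implies all of them. A conformal homeomorphism has a locally square integrable derivative, so $W^{1,2}$-removability implies conformal removability. Ntalampekos \cite{N26}, relying on results announced by OpenAI, has recently obtained the converse for compact sets.

The known results for $\SLE$ concern $p=2$. For $\kappa<4$ the curve bounds H\"older domains \cite{RS}, and removability follows from the work of Jones and Smirnov \cite{JS}. At $\kappa=4$ the curve has very narrow bottlenecks and the Jones--Smirnov condition fails \cite{KMSreg}. Kavvadias, Miller, and Schoug \cite{KMS} nevertheless proved that $\SLE_4$ is conformally removable, by combining an exploration of level lines of the Gaussian free field with an $L^2$ estimate along hyperbolic geodesics. They extended this in \cite{KMSns} to those $\kappa\in(4,8)$ for which the adjacency graph of complementary components is connected, which by \cite{GP} includes all $\kappa\in(4,\kappa_0)$ with $\kappa_0\approx5.62$. For $\kappa$ near $8$ the range is not conformally removable \cite{LZ}. For comparison, Doherty and Miller \cite{DM} showed that the graph of Brownian motion is $W^{1,p}$-removable only for $p=\infty$. We know of no earlier removability result for $\SLE_4$ with $p<2$, nor of one with $p=1$ for any $\kappa>0$.

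Our main result is that the simple $\SLE$ curves are removable on the whole scale.

\begin{theorem}
\label{thm:main}
Fix $\kappa\in(0,4]$ and let $X$ be the range of an $\SLE_\kappa$ in $\h$ from $0$ to $\infty$. Then $X$ is a.s.\ $\BV$-removable. In particular, the following hold a.s.
\begin{enumerate}[(i)]
\item $X$ is $W^{1,p}$-removable for every $p\in[1,\infty]$.
\item If $U\subseteq\C$ is open, $f\colon U\to\C$ is continuous and holomorphic on $U\setminus X$, and $f'\in L^1_\loc(U)$, then $f$ is holomorphic on $U$.
\end{enumerate}
\end{theorem}

Part (ii) contains the main theorem of \cite{KMS}, which we do not use. Continuity is clearly needed, as the indicator function of one side of the curve shows. The integrability assumption cannot be relaxed either.

\begin{theorem}
\label{thm:sharp}
In the setting of Theorem~\ref{thm:main}, there a.s.\ exists a continuous $f\colon\C\to\C$ which is holomorphic on $\C\setminus X$, is not entire, and has $f'$ in weak $L^1$. In particular $f'\in L^p_\loc(\C)$ for every $p<1$.
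\end{theorem}

Our last result shows that Theorem~\ref{thm:main} does not extend to all of the conformally removable $\SLE$ curves.

\begin{theorem}
\label{thm:nonsimple}
Fix $\kappa\in(16/3,8)$ and $1\leq p<3\kappa/8-1$. The range of an $\SLE_\kappa$ in $\h$ from $0$ to $\infty$ is a.s.\ not $W^{1,p}$-removable.
\end{theorem}

Thus for $\kappa\in(16/3,\kappa_0)$ the range is conformally removable but not $W^{1,1}$-removable. We do not determine whether it is $W^{1,1}$-removable for $\kappa\in(4,16/3]$, nor whether the bound on $p$ in Theorem~\ref{thm:nonsimple} is sharp.

Theorem~\ref{thm:main} rests on a new sufficient condition for removability, Theorem~\ref{thm:criterion}. As in \cite{KMS}, the condition asks that points of $X$ be surrounded by small good annuli. Here an annulus $A$ is good if $X\cap A$ admits a quantitatively injective Lipschitz map $F$ into $\R$. The level sets of a continuous function $f$ are disjoint, so $F$ sends the part in $X$ of all but countably many of them to a null set. Such a level set cannot cross $A$ without having a definite amount of length outside of $X$. A density argument then shows that the non-degenerate components of a typical level set meet $X$ in zero length, and this makes $f$ absolutely continuous on lines.

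Two facts about $\SLE$ are needed to check the condition. The first is that there is a Lipschitz function which is strictly increasing along the curve. We prove this by a recursion which is free to discard the parts of the curve lying behind narrow bottlenecks; it is in the spirit of flow constructions on random trees \cite{Fal}. The second is that the probability of visiting a disk of radius $\epsilon$, moving far away, and returning is $O(\epsilon^\alpha)$ for some $\alpha>1$, uniformly in the domain. Together with reversibility, this replaces the use of the free field in \cite{KMS}.

\subsection*{Outline and strategy}
Section~\ref{sec:prelim} records the results which we use. The Lipschitz function is constructed in Section~\ref{sec:lipschitz}, and the return estimate is proved in Section~\ref{sec:return}. In Section~\ref{sec:hypotheses} we combine the two across scales and deduce Theorem~\ref{thm:main} from the removability theorem, which is stated and proved in Section~\ref{sec:criterion}. Theorems~\ref{thm:sharp} and~\ref{thm:nonsimple} are proved in Section~\ref{sec:non}.

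\subsection*{Notation}
We write $\h$ for the upper half-plane, $\D$ for the unit disk, $B(z,r)$ for an open disk, and $B_r=B(0,r)$. Lebesgue measure in dimension $n$ is $\Leb_n$ and $s$-dimensional Hausdorff measure is $\CH^s$. We set
\[ A(z,r)=\{w\in\C: r/4\leq|w-z|\leq r/2\}. \]
The notation $a\lesssim b$ means that $a\leq Cb$ for a constant $C$, which depends only on $\kappa$ unless we say otherwise. We often identify a curve with its range.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Distortion}
Let $(D,z)$ be $(\h,i)$ or $(\D,0)$ and let $K\subseteq D$ be compact. By Koebe's theorems and the compactness of normalized univalent functions, there is $c_K>0$ such that every univalent $f$ on $D$ satisfies
\begin{equation}
\label{eq:koebe}
c_K|f'(z)||x-y|\leq|f(x)-f(y)|\leq c_K^{-1}|f'(z)||x-y|\quad\text{for}\quad x,y\in K.
\end{equation}

\subsection{Chordal $\SLE$}
Let $\eta$ be an $\SLE_\kappa$ in $\h$ from $0$ to $\infty$ with $\kappa\in(0,8)$, parameterized by capacity, with Loewner maps $(g_t)$ and driving function $W$. By \cite{RS}, $\eta$ is continuous and tends to $\infty$, and it a.s.\ misses any given point of $\R\setminus\{0\}$. For $\kappa\leq4$ it is simple and $\eta((0,\infty))\subseteq\h$. The map $f_t=g_t^{-1}(\cdot+W_t)$ extends continuously to $\ol\h$ with $f_t(0)=\eta(t)$. By scaling and the conformal Markov property, for $t\geq0$ and $y>0$ we have
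\begin{equation}
\label{eq:markov}
\eta(t+y^2s)=f_t(y\,\eta^{t,y}(s))\quad\text{for}\quad s\geq0,
\end{equation}
where $\eta^{t,y}$ is an $\SLE_\kappa$ which is independent of $\eta|_{[0,t]}$.

An $\SLE_\kappa$ in a simply connected domain $D$ always means a chordal one between two distinct prime ends. By \cite[Proposition~4]{Bef} and Koebe's theorems, it satisfies
\begin{equation}
\label{eq:onepoint}
\p[\dist(z,\eta)\leq\epsilon\,\dist(z,\partial D)]\lesssim\epsilon^{1-\kappa/8}\quad\text{for}\quad z\in D,\ \epsilon\in(0,1).
\end{equation}
In particular its range has zero area.

\subsection{Exploring from both ends}
\label{subsec:twosided}
Let $\kappa\leq4$, let $\eta$ be an $\SLE_\kappa$ in $D$, and let $B=B(z,r)$ with $\ol B\subseteq D$. Let $\CF(B)$ be generated by $\eta$ and by its time-reversal, each stopped upon first hitting $\ol B$. If $\eta$ hits $\ol B$, we call the union of the two stopped curves the \emph{outer part}. The \emph{inner part} $\eta[B]$ is the arc between the first and last visits to $\ol B$; it is empty if there are no visits. The time-reversal of $\eta$ is again an $\SLE_\kappa$ \cite{Zhan}, so two applications of the Markov property give the following.

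\emph{Given $\CF(B)$, on the event that the first and last visits to $\ol B$ are distinct, $\eta[B]$ is an $\SLE_\kappa$ between the two tips in the complement in $D$ of the outer part.}

This complement is simply connected and its boundary is at distance exactly $r$ from $z$. The event in question belongs to $\CF(B)$ and occurs whenever $\eta$ hits $B$.

We also need an escape estimate. Let $0<r<R$ and let $D\supseteq B_r$ be simply connected with $\partial B_R\not\subseteq D$. Let $v(x)$ be the probability that a Brownian motion from $x$ hits $\partial B_R$ before $\partial D\cup\partial B_r$. The excursion measure $\CE_D(r,R)$ is the integral over $\partial B_r$ of the outward radial derivative of $v$; it increases with $D$. Suppose that $\kappa\leq4$ and that $\eta$ is an $\SLE_\kappa$ in $D$ between two points of $\partial D\cap\partial B_r$, viewed as prime ends reached from $B_r$. Field and Lawler \cite[Proposition~3.2 and Lemma~3.3]{FL} show that $\eta$ hits $\partial B_R$ with probability $\lesssim\CE_D(r,R)^{8/\kappa-1}$ (take the reference curve there to be the chord between the endpoints, as in the proof of their Proposition~3.5). Since $8/\kappa-1\geq1$ and probabilities are at most $1$,
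\begin{equation}
\label{eq:escape}
\p[\eta\cap\partial B_R\neq\emptyset]\lesssim\CE_D(r,R).
\end{equation}

\subsection{Good sets}
A \emph{gauge} is a continuous non-decreasing function $\omega\colon[0,\infty)\to[0,\infty)$ which vanishes exactly at $0$.

\begin{definition}
A compact set $Y\subseteq\C$ is \emph{$(\omega,r)$-good} if there is a $1$-Lipschitz function $F\colon Y\to\R$ such that $|F(x)-F(y)|\geq r\,\omega(|x-y|/r)$ for all $x,y\in Y$.
\end{definition}

Compact subsets of good sets are good. Recall that a real $1$-Lipschitz function on a subset of $\C$ has a $1$-Lipschitz extension to $\C$. By the Arzel\`a--Ascoli theorem, the $(\omega,r)$-good sets therefore form a closed family for the Hausdorff metric, so that goodness is a measurable property.

\section{A Lipschitz function which increases along $\SLE$}
\label{sec:lipschitz}

Throughout Sections~\ref{sec:lipschitz}--\ref{sec:hypotheses} we fix $\kappa\in(0,4]$. The goal of this section is the following.

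\begin{proposition}
\label{prop:good}
For each $\epsilon>0$ there is a gauge $\omega$ with the following property. If $D\ni0$ is simply connected with $\dist(0,\partial D)=1$ and $\eta$ is an $\SLE_\kappa$ in $D$, then $\eta\cap\ol{B_{1/2}}$ is $(\omega,1)$-good with probability at least $1-\epsilon$.
\end{proposition}

In the three lemmas which precede the proof, $\eta$ is an $\SLE_\kappa$ in $\h$ from $0$ to $\infty$.

\subsection{A derivative estimate}
The distortion theorem gives $|f_t'(iy)|\gtrsim y$ for bounded $t$ and $y$. We only need to beat this by a large constant.

\begin{lemma}
\label{lem:derivative}
For each $\Lambda>0$, we have $\p[|f_t'(iy)|\geq\Lambda y]\to1$ as $y\to0$, uniformly in $t\in[2,3]$.
\end{lemma}
\begin{proof}
By \cite[Lemma~3.1]{RS}, $f_t'(iy)$ has the law of $h_t'(iy)$, where $\partial_sh_s=-2/(h_s-W_s)$ and $h_0(z)=z$. Write $Z_s=h_s(iy)-W_s=U_s+iV_s$ and
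\[ R_s=\int_0^s\frac{U_u^2}{|Z_u|^4}\,du,\qquad S_s=\int_0^s\frac{V_u^2}{|Z_u|^4}\,du. \]
Then $d\log|h_s'(iy)|=2(dR_s-dS_s)$ and $d\log V_s=2(dR_s+dS_s)$. Also $V_s^2\leq y^2+4s$. For $y\leq1$ and $t\leq3$ we get
\[ |h_t'(iy)|/y=e^{4R_t}/V_t\geq e^{4R_t}/4. \]
By scaling, $R_t$ has the law of $R_{t/y^2}$ for the process started from $Z_0=i$. It thus suffices to show that $R_\infty=\infty$ a.s.\ when $Z_0=i$.

It\^o's formula gives $\log|Z_s|=(2+\kappa/2)(S_s-R_s)+N_s$, where $N$ is a local martingale with quadratic variation $\kappa R$. Suppose that $R_\infty<\infty$, so that $N$ converges. If $S_\infty<\infty$ then $|Z|$ is bounded, which contradicts $R_\infty+S_\infty=\int_0^\infty|Z_s|^{-2}ds$. If $S_\infty=\infty$ then $\log(|Z_s|/V_s)=\frac\kappa2S_s+O(1)\to\infty$. Hence $U_s^2/V_s^2\to\infty$, and $dR=(U^2/V^2)\,dS$ contradicts $R_\infty<\infty$.
\end{proof}

\subsection{The cost of a cover}
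Given a curve $\gamma$, the \emph{cost} of a finite family of closed time intervals $[s_i,t_i]$ is $\sum_i|\gamma(t_i)-\gamma(s_i)|$. Let $\Phi_k(\gamma)$ be the infimum of the costs of covers of $[2,3]$ by at most $k$ subintervals of $[1,4]$, so that $\Phi_0=\infty$, and let $\Phi=\inf_k\Phi_k$. These functionals are upper semicontinuous in $\gamma|_{[1,4]}$, hence measurable.

\begin{lemma}
\label{lem:cost}
Almost surely, $\Phi(\eta)>0$.
\end{lemma}
\begin{proof}
\emph{Step 1. Setup.} Fix $\epsilon\in(0,1/10)$ and a compact set $K\subseteq\h$ with $\p[\eta([1,4])\subseteq K]\geq1-\epsilon$. Let $c_K$ be as in~\eqref{eq:koebe}. For an integer $n\geq16/\epsilon$ and $0\leq j<n$, set
\[ y=(4n)^{-1/2},\qquad t_j=2+j/n,\qquad \eta_j=\eta^{t_j,y}|_{[0,4]},\qquad a_j=y|f_{t_j}'(iy)|. \]
The curve $\eta_j$ is independent of $\eta|_{[0,t_j]}$ and is determined by $\eta|_{[0,t_j+1/n]}$. Let $G_j=\{c_Ka_j\geq8/n\}$, which is determined by $\eta|_{[0,t_j]}$. As $1/n=4y^2$, Lemma~\ref{lem:derivative} allows us to fix $n$ so that $\p[G_j]\geq1-\epsilon$ for all $j$. By Markov's inequality, at least $n/2$ of the $G_j$ occur with probability at least $1-2\epsilon$. Since $\eta$ is simple,
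\[ \Delta=\min\{|\eta(t)-\eta(s)|:s,t\in[1,4],\ |t-s|\geq y^2\} \]
is a.s.\ positive. Fix $x>0$ with $\p[\Delta\geq x]\geq1-\epsilon$. We will show by induction that
\begin{equation}
\label{eq:induction}
p_k:=\p[\eta([1,4])\subseteq K,\ \Phi_k(\eta)\geq x]\geq1-5\epsilon\quad\text{for all}\quad k\geq0.
\end{equation}
The events decrease in $k$ and $\epsilon$ is arbitrary, so this proves the lemma. The case $k=0$ is clear. Let $k\geq1$ and assume~\eqref{eq:induction} for $k-1$, so that $p_{k-1}\geq1/2$.

\step{Step 2. Many pieces are expensive.} Let $H_j=\{\eta_j([1,4])\subseteq K,\ \Phi_{k-1}(\eta_j)\geq x\}$. The terms of $\sum_j\one_{G_j}(\one_{H_j}-p_{k-1})$ are martingale differences with variance at most $1/4$. By Chebyshev's inequality, the sum is at least $-n/8$ off an event of probability $16/n\leq\epsilon$. Consequently, with probability at least $1-5\epsilon$ we have $\eta([1,4])\subseteq K$ and $\Delta\geq x$, and $G_j\cap H_j$ occurs for at least $n/4-n/8=n/8$ values of $j$. We work on this event.

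\step{Step 3. Every cover is expensive.} Consider a cover of $[2,3]$ by at most $k$ subintervals of $[1,4]$. If one of them has length at least $y^2$, the cost is at least $\Delta\geq x$. Otherwise, those intervals which meet $[t_j+2y^2,t_j+3y^2]$ lie in $(t_j+y^2,t_j+4y^2)$. These $n$ families of intervals are disjoint and non-empty, so each has at most $k-1$ members. After the time change in~\eqref{eq:markov}, the $j$th family is admissible for $\Phi_{k-1}(\eta_j)$. By~\eqref{eq:koebe} for the map $z\mapsto f_{t_j}(yz)$, on $G_j\cap H_j$ its cost for $\eta$ is at least $c_Ka_jx\geq8x/n$. The total cost is therefore at least $x$, which proves~\eqref{eq:induction}.
\end{proof}

\begin{lemma}
\label{lem:lipschitz}
For each $N>0$ there is a.s.\ a $1$-Lipschitz function $F\colon\eta([0,N])\to\R$, depending measurably on $\eta$, such that $F\circ\eta$ is strictly increasing.
\end{lemma}
\begin{proof}
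For $0\leq a\leq b\leq N$, let $\Psi(a,b)$ be the infimum of the costs of finite covers of $[a,b]$ by subintervals of $[0,N]$. We claim that a.s.\ $\Psi(a,b)>0$ whenever $a<b$. Choose rationals $t,y>0$ with $[t+y^2,t+4y^2]\subseteq[a,b]$. Since $\eta$ is simple, the covers which use an interval of length at least $y^2$ have costs bounded away from $0$. By~\eqref{eq:markov} and~\eqref{eq:koebe}, every other cover has cost at least $c\,\Phi(\eta^{t,y})$, where $c>0$ does not depend on the cover. The claim follows from Lemma~\ref{lem:cost}.

Set $F_{a,b}(t)=\Psi(a,(t\wedge b)\vee a)$. Adding the interval $[s,t]$ to a cover shows that
\[ 0\leq F_{a,b}(t)-F_{a,b}(s)\leq|\eta(t)-\eta(s)|\quad\text{for}\quad 0\leq s<t\leq N. \]
Moreover $F_{a,b}(a)=0<F_{a,b}(b)$ if $a<b$. Enumerate the pairs of rationals $a<b$ in $[0,N]$ as $(a_n,b_n)_{n\geq1}$ and take $F(\eta(t))=\sum_n2^{-n}F_{a_n,b_n}(t)$.
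\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
\emph{Step 1. The half-plane.} Let $\eta'$ be an $\SLE_\kappa$ in $\h$ from $0$ to $\infty$ and let $K\subseteq\h$ be compact. By transience there is $N$ such that $\eta'\cap K\subseteq\eta'([0,N])$ with probability at least $1-\epsilon/2$. Let $F$ be given by Lemma~\ref{lem:lipschitz}. By compactness,
\[ m_n=\inf\{|F(x)-F(y)|:x,y\in\eta'([0,N]),\ |x-y|\geq1/n\} \]
is a.s.\ positive. Pick $c_n>0$ with $\p[m_n<c_n]\leq\epsilon2^{-n-1}$, and then a gauge $\omega_K\leq c_1$ such that $\omega_K\leq c_{n+1}$ on $[0,1/n]$ for each $n\geq1$. Then $\eta'\cap K$ is $(\omega_K,1)$-good with probability at least $1-\epsilon$.

\step{Step 2. General domains.} Let $\phi\colon D\to\h$ be the conformal map which takes the endpoints of $\eta$ to $0$ and $\infty$ and has $|\phi(0)|=1$. Put $\eta'=\phi(\eta)$ and $w=\phi(0)$. By the Schwarz--Pick lemma, $\phi(\ol{B_{1/2}})$ lies within a universally bounded hyperbolic distance of $w$. By Koebe's theorem, $|\phi'(0)|$ is comparable to $\im(w)$.

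The closed set $\eta'$ a.s.\ misses $\pm1$. Hence there is $\delta>0$, depending only on $\epsilon$ and $\kappa$, such that if $\im(w)<\delta$ then $\eta\cap\ol{B_{1/2}}$ is empty with probability at least $1-\epsilon$. If $\im(w)\geq\delta$, then by~\eqref{eq:koebe} the map $\phi$ is $L$-bi-Lipschitz from $\ol{B_{1/2}}$ into a compact set $K\subseteq\h$, where $L$ and $K$ depend only on $\delta$. If $F$ shows that $\eta'\cap K$ is $(\omega_K,1)$-good, then $L^{-1}F\circ\phi$ shows that $\eta\cap\ol{B_{1/2}}$ is $(\omega,1)$-good for $\omega(u)=L^{-1}\omega_K(u/L)$.
\end{proof}

\section{The return estimate}
\label{sec:return}

In this section we bound the probability that the curve travels far between two visits to a small disk. Sharp four-arm estimates for $\kappa\in(8/3,4]$ are proved in \cite{GNQ}. We need uniformity in the domain and the endpoints, but any exponent larger than $1$ will do, and for this there is a short argument.

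\begin{proposition}
\label{prop:return}
There are $\alpha>1$ and $C_0>0$, depending only on $\kappa$, such that the following holds. If $D\ni0$ is simply connected with $\dist(0,\partial D)=1$ and $\eta$ is an $\SLE_\kappa$ in $D$, then
\[ \p[\eta[B_\epsilon]\not\subseteq B_{1/4}]\leq C_0\epsilon^\alpha\quad\text{for all}\quad\epsilon\in(0,1/100). \]
\end{proposition}

The Beurling estimate will give $\alpha=3/2-\kappa/8$, which is not enough when $\kappa=4$. The next lemma provides the missing gain. We write $G_D$ for the Green's function of $D$, normalized so that $G_\D(0,w)=-\log|w|$ and extended by $0$ off $D$.

\begin{lemma}
\label{lem:green}
Let $\eta$ be an $\SLE_4$ in $\D$ between any two boundary points. Parameterize it by $t\in[0,T)$ so that $\D\setminus\eta([0,t])$ has conformal radius $e^{-t}$ seen from $0$. For each $c\in(0,1)$ there is $C>0$, depending only on $c$, such that
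\[ \E\big[G_{\D\setminus\eta([0,t])}(0,w)\one_{\{t<T\}}\big]\leq Ce^{-17t/16}\quad\text{for}\quad t\geq1,\ c\leq|w|<1. \]
\end{lemma}
\begin{proof}
\emph{Step 1. Setup.} In this proof $(g_t)$ denotes the radial Loewner flow and $e^{iW}$ its driving function. Let $e^{i(W_t+\theta_t)}$, with $\theta_t\in(0,2\pi)$, be the image of the target point under $g_t$. By \cite[Theorem~3]{SW}, up to time $T$ the curve is a radial $\SLE_4(-2)$ with its force point at the target. That is, for a standard Brownian motion $b$,
\[ dW_t=2\,db_t+u_t\,dt,\qquad d\theta_t=-2\,db_t,\qquad\text{where}\quad u_t=\cot(\theta_t/2). \]
The curve a.s.\ misses $w$, so we can write $g_t(w)=e^{i(W_t+\zeta_t)}$ with $\zeta$ continuous. Then $Y_t=\im(\zeta_t)$ is the Green's function in the statement, and
\[ d\zeta_t=(v_t-u_t)\,dt-2\,db_t,\qquad\text{where}\quad v=v_1+iv_2=\cot(\zeta/2). \]
Put $s=\sin(\theta/2)$ and $s'=|\sin(\zeta/2)|$. We have the elementary identities
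\[ 1+u^2=s^{-2},\qquad 1+|v|^2=\frac{\cosh Y}{(s')^2},\qquad v_2=-\frac{\sinh Y}{2(s')^2}. \]

\step{Step 2. A supermartingale.} By It\^o's formula,
\begin{align*}
d\log s&=-u\,db-\tfrac12(1+u^2)\,dt,\\
d\log s'&=-v_1\,db-\tfrac12(1+uv_1)\,dt,\\
d\log\sinh Y&=-\tfrac12(1+|v|^2)\,dt.
\end{align*}
Let $M_t=e^{17t/16}s_t^{1/2}(s_t')^{3/4}\sinh Y_t$. The terms in $uv_1$ cancel, and the drift of $M$ equals
\[ -M\Big(\frac1{16}+\frac{u^2}{8}+\frac{7v_1^2}{32}+\frac{v_2^2}{2}\Big)\leq-\frac{M}{16}(1+u^2+|v|^2). \]
As $M\geq0$, localization and monotone convergence give
\[ \E\int_0^TM_t(1+u_t^2+|v_t|^2)\,dt\leq16M_0. \]
Here $M_0$ is bounded in terms of $c$, because $Y_0\leq\log(1/c)$.

\step{Step 3. Conclusion.} With $m=\min(s,s')\leq1$ we have $1+u^2+|v|^2\geq m^{-2}$ and $s^{1/2}(s')^{3/4}\geq m^2$. Hence the integrand above is at least $e^{17t/16}Y_t$. Since $Y_t\one_{\{t<T\}}$ is non-increasing, integrating over $[t-1,t]$ proves the lemma.
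\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:return}]
\emph{Step 1. Reduction to harmonic measure.} Let $\tau$ be the first time that $\eta$ hits $\ol{B_{2\epsilon}}$. On $\{\tau<\infty\}$, let $D'=D\setminus\eta([0,\tau])$ and let $h(x)$ be the probability that a Brownian motion from $x$ hits $\partial B_{1/4}$ before leaving $D'$. The complement in $D$ of the outer part of $\eta$ for $B_\epsilon$ is contained in $D'$. By Section~\ref{subsec:twosided} and~\eqref{eq:escape},
\[ \p[\eta[B_\epsilon]\not\subseteq B_{1/4}\mid\CF(B_\epsilon)]\lesssim\CE_{D'}(\epsilon,1/4)\one_{\{\tau<\infty\}}. \]
The function $h$ is harmonic in $B_{2\epsilon}$, so Harnack's inequality gives $h\leq7h(0)$ on $\partial B_{3\epsilon/2}$. The function $v$ which defines $\CE_{D'}(\epsilon,1/4)$ is at most $h$ and vanishes on $\partial B_\epsilon$. By the maximum principle, $v(x)\lesssim h(0)\log(|x|/\epsilon)$ for $\epsilon\leq|x|\leq3\epsilon/2$, so $\CE_{D'}(\epsilon,1/4)\lesssim h(0)$. It remains to bound $\E[h(0)\one_{\{\tau<\infty\}}]$.

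\step{Step 2. The case $\kappa<4$.} The Beurling estimate gives $h(0)\lesssim\epsilon^{1/2}$. By~\eqref{eq:onepoint} we can take $\alpha=3/2-\kappa/8>1$.

\step{Step 3. The case $\kappa=4$.} Let $A=B_{1/4}\setminus B_{1/8}$ and $\psi(w)=(|w|-1/8)_+^2$. Then $\psi$ is $C^{1,1}$, satisfies $\Delta\psi\leq4\cdot\one_A$ in $B_{1/4}$, and equals $1/64$ on $\partial B_{1/4}$. Dynkin's formula for a Brownian motion from $0$ stopped upon leaving $D'\cap B_{1/4}$ yields
\[ h(0)\lesssim\int_AG_{D'}(0,w)\,d\Leb_2(w). \]
Map $D$ conformally onto $\D$, fixing $0$. By Koebe's theorems, the image of $A$ is at a universally positive distance from $0$. Moreover, the conformal radius of $D$ is at least $1$ and that of $D'$ is at most $8\epsilon$. In the parameterization of Lemma~\ref{lem:green}, $\tau$ therefore comes after $t=\log(1/(9\epsilon))>1$. The lemma and the monotonicity of the Green's function give $\E[h(0)\one_{\{\tau<\infty\}}]\lesssim\epsilon^{17/16}$.
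\end{proof}

\section{$\SLE_\kappa$ satisfies the hypotheses of the removability theorem}
\label{sec:hypotheses}

\subsection{Setup and main statement}
Given a gauge $\omega$, we call $A(z,r)$ \emph{good} if $\eta\cap A(z,r)$ is $(\omega,r)$-good, and \emph{bad} otherwise. Let $\alpha$ be as in Proposition~\ref{prop:return} and fix $\beta\in(1,\alpha)$.

\begin{proposition}
\label{prop:scales}
There exist an integer $L\geq7$ and a gauge $\omega$ with the following property. Let $D\ni0$ be simply connected with $\dist(0,\partial D)=1$ and let $\eta$ be an $\SLE_\kappa$ in $D$. For $\ell\geq0$, let $E_\ell$ be the event that $\eta$ hits $B(0,2^{-\ell})$ and $A(0,2^{-k})$ is bad for every $0\leq k\leq\ell-L$. Then $\p[E_\ell]\leq2^{\beta(L-\ell)}$.
\end{proposition}
\begin{proof}
\emph{Step 1. Setup.} Choose $L\geq7$ large and then $\epsilon>0$ small so that
\begin{equation}
\label{eq:choice}
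\epsilon2^{\beta L}+C_02^\alpha\sum_{j>L}2^{-(\alpha-\beta)j}+C_02^{-\beta L}\leq1.
\end{equation}
Let $\omega$ be given by Proposition~\ref{prop:good} for this $\epsilon$. Let $q_\ell$ be the supremum of $\p[E_\ell]$ over all domains and endpoints as in the statement. We prove that $q_\ell\leq2^{\beta(L-\ell)}$ by induction; this is trivial for $\ell<L$.

Let $\ell\geq L$ and $A=A(0,1)$. For $j\geq1$, write $O_j$, $\eta_j$, and $\CF_j$ for the outer part, the inner part, and the $\sigma$-algebra associated with $B(0,2^{-j})$. Let $J$ be the smallest $j\in[L,\ell]$ such that $\eta$ hits $\ol{B(0,2^{-j})}$ and $O_j\cap A$ is not $(\omega,1)$-good, with $J=\infty$ if there is none. Then $\{J=j\}\in\CF_j$.

\step{Step 2. Restarting at scale $J$.} For $k\geq j$, the annulus $A(0,2^{-k})$ is disjoint from $O_j$, so its goodness is decided by $\eta_j$. By Section~\ref{subsec:twosided} and scaling, $\p[E_\ell\mid\CF_j]\leq q_{\ell-j}$ for $1\leq j\leq\ell$.

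If $J=L$ then $\eta\cap\ol{B_{1/2}}$ is not $(\omega,1)$-good, since subsets of good sets are good. Hence $\p[J=L]\leq\epsilon$. If $J=j>L$ then $O_j\cap A\neq O_{j-1}\cap A$, so $\eta_{j-1}$ meets $A$ and is not contained in $B_{1/4}$. By Proposition~\ref{prop:return}, $\p[J=j]\leq C_02^{-\alpha(j-1)}$. Finally, on $E_\ell\cap\{J=\infty\}$ the set $O_\ell\cap A$ is good while $\eta\cap A$ is not. Then $\eta_\ell$ meets $A$, which has probability at most $C_02^{-\alpha\ell}$. Altogether,
\[ q_\ell\leq\epsilon q_{\ell-L}+C_0\sum_{j=L+1}^{\ell}2^{-\alpha(j-1)}q_{\ell-j}+C_02^{-\alpha\ell}. \]
By the induction hypothesis and~\eqref{eq:choice}, the right side is at most $2^{\beta(L-\ell)}$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eta$ be the curve and let $L$, $\omega$ be as in Proposition~\ref{prop:scales}. Let $\CA$ be the countable family of good annuli $A(z,2^{-k})$, where $k\geq1$ is an integer and $z$ has dyadic rational coordinates. Hypothesis~(I) of Theorem~\ref{thm:criterion} holds with $\delta=\omega(1/16)$. We now check~(II).

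Fix $m\geq1$ and let $K_m=\{x:|x|\leq m,\ \im(x)\geq2^{1-m}\}$. For $n>m$, consider the $O(m^24^n)$ disks $B(z,2^{-n})$ with $z\in2^{-n}\Z^2$ which meet $K_m$. They cover $K_m$ and their centers satisfy $\im(z)>2^{-m}$. Call such a disk \emph{exceptional} if $\eta$ hits it and $A(z,2^{-k})$ is bad for all $m\leq k\leq n-L$. Conditioning on $\CF(B(z,2^{-m}))$ and applying Proposition~\ref{prop:scales} to the rescaled inner part, we see that this has probability at most $2^{\beta(L+m-n)}$.

Since $\beta>1$, the sum of the radii of the exceptional disks over all $n>m$ has finite expectation. Thus the set $N_m$ of points which lie in infinitely many of them a.s.\ satisfies $\CH^1(N_m)=0$. Let $x\in X\cap\h$ lie in no $N_m$. For each large $m$ we have $x\in K_m$, so $x$ lies in a disk $B(z,2^{-n})$ as above which is not exceptional. As $\eta$ hits this disk, $A(z,2^{-k})\in\CA$ for some $m\leq k\leq n-L$, and $|x-z|<2^{-k}/4$. This proves~(II), so $X$ is a.s.\ $\BV$-removable.

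If $f$ is continuous on $U$ and in $W^{1,p}(U\setminus X)$, then $|Df|(U'\setminus X)<\infty$ for each bounded open $U'\subseteq U$. So the distributional gradient of $f$ on $U'$ is a measure which gives no mass to $X$, and it therefore equals $\one_{U'\setminus X}\nabla f\,d\Leb_2$. As $\Leb_2(X)=0$, this proves~(i). In the setting of~(ii) we obtain that $f\in W^{1,1}_\loc(U)$ with $\ol\partial f=0$ a.e., so $f$ is holomorphic by Weyl's lemma.
\end{proof}

\section{Removability theorem}
\label{sec:criterion}

\subsection{Setup and statement}
Let $X\subseteq\C$ be closed. Suppose that there are $\delta>0$ and a countable family $\CA$ of annuli $A(z,r)$ with the following two properties.
\begin{enumerate}[(I)]
\item For each $A=A(z,r)\in\CA$ there is an injective $1$-Lipschitz function $F_A\colon X\cap A\to\R$ such that $|F_A(x)-F_A(y)|\geq\delta r$ whenever $|x-y|\geq r/16$.
\item For $\CH^1$-a.e.\ $x\in X$ there are annuli $A(z,r)\in\CA$ with $x\in B(z,r/4)$ and $r$ arbitrarily small.
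\end{enumerate}

\begin{theorem}
\label{thm:criterion}
Under these assumptions, $X$ is $\BV$-removable.
\end{theorem}

\subsection{Main lemma}
Put $c=\min(\delta,1/8)$.

\begin{lemma}
\label{lem:crossing}
Let $A=A(z,r)\in\CA$ and let $\Gamma\subseteq A$ be a continuum which meets both boundary circles. If $\Leb_1(F_A(\Gamma\cap X))=0$, then $\CH^1(\Gamma\setminus X)\geq cr$.
\end{lemma}
\begin{proof}
Extend $F_A$ to a $1$-Lipschitz function on $\C$. Then $F_A(\Gamma)$ is an interval of length at most $\CH^1(\Gamma\setminus X)$. If $\CH^1(\Gamma\setminus X)<\delta r$, then~(I) gives $\diam(\Gamma\cap X)\leq r/16$. The $1$-Lipschitz function $w\mapsto|w-z|$ then maps $\Gamma$ onto an interval of length $r/4$ and $\Gamma\cap X$ into an interval of length $r/16$. Hence $\CH^1(\Gamma\setminus X)\geq3r/16$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}
\emph{Step 1. Setup.} Let $U$ be open and let $f\colon U\to\R$ be continuous with $|Df|(U\setminus X)<\infty$. Until Step~4 we assume that $f$ is smooth on $U\setminus X$. Fix a closed rectangle $Q\subseteq U$ with sides parallel to the axes. Let $Z$ be the union of all non-degenerate continua in $Q$ on which $f$ is constant. The union of those with diameter at least $1/n$ is compact, by compactness of the Hausdorff metric, so $Z$ is $\sigma$-compact.

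\step{Step 2. For a.e.\ $t$ we have $\CH^1(Z\cap X\cap f^{-1}(t))=0$.} Let $\nu_t$ be the restriction of $\CH^1$ to $(Q\cap f^{-1}(t))\setminus X$. By the coarea formula,
\[ \int_\R\nu_t(\C)\,dt=\int_{Q\setminus X}|\nabla f|\,d\Leb_2<\infty. \]
For $A\in\CA$, the compact sets $F_A(X\cap A\cap Q\cap f^{-1}(t))$, $t\in\R$, are pairwise disjoint because $F_A$ is injective. Only countably many of them can have positive measure. So for a.e.\ $t$ the measure $\nu_t$ is finite and these sets are null for all $A\in\CA$. Fix such a $t$.

Suppose that $x\in Z\cap X\cap f^{-1}(t)$ has the property in~(II). It lies on a non-degenerate continuum in $Q\cap f^{-1}(t)$. For each small enough $A(z,r)$ as in~(II), this continuum has a subcontinuum in $A(z,r)$ which meets both boundary circles. As $A(z,r)\subseteq B(x,r)$, Lemma~\ref{lem:crossing} shows that
\begin{equation}
\label{eq:density}
\nu_t(B(x,r))\geq cr\quad\text{for arbitrarily small}\quad r.
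\end{equation}
The set of $x\in X$ which satisfy~\eqref{eq:density} is $\CH^1$-null. Indeed, $\nu_t(X)=0$, so for each $\epsilon>0$ there is an open set $O\supseteq X$ with $\nu_t(O)<\epsilon$. By the Vitali covering lemma, the set in question is covered by disks $B(x_i,5r_i)$, where the disks $B(x_i,r_i)\subseteq O$ are disjoint and satisfy~\eqref{eq:density}. Thus $\sum_ir_i\leq\epsilon/c$. Together with~(II), this proves the claim.

\step{Step 3. Absolute continuity on lines.} The set $\{(\im(x),f(x)):x\in Z\cap X\}$ is $\sigma$-compact. By Step~2, its slice at a.e.\ value of the second coordinate is null. By Fubini's theorem, a.e.\ horizontal line $\ell$ therefore satisfies
\[ \Leb_1(f(Z\cap X\cap\ell))=0\quad\text{and}\quad\int_{(Q\cap\ell)\setminus X}|\nabla f|\,d\CH^1<\infty. \]
Fix such a line and a segment $[x,x']\subseteq Q\cap\ell$. If $t$ lies strictly between $f(x)$ and $f(x')$, then the compact set $Q\cap f^{-1}(t)$ separates $x$ from $x'$ in $Q$. By the Phragm\'en--Brouwer property of $Q$ \cite[Chapter~II.4]{Wil}, so does one of its components. This component meets $[x,x']$, and it is non-degenerate because no point separates $Q$. Hence $t\in f(Z\cap[x,x'])$. By the choice of $\ell$, a.e.\ such $t$ belongs to $f([x,x']\setminus X)$. Consequently,
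\[ |f(x')-f(x)|\leq\Leb_1\big(f([x,x']\setminus X)\big)\leq\int_{[x,x']\setminus X}|\nabla f|\,d\CH^1. \]
So $f$ is absolutely continuous on $Q\cap\ell$, with zero derivative a.e.\ on $X$. The same holds for vertical lines and for every $Q$. Therefore $f\in W^{1,1}_\loc(U)$ and $|Df|(U)=|Df|(U\setminus X)$.

\step{Step 4. The general case.} We use the standard smoothing of $\BV$ functions \cite[Theorem~3.9]{AFP}. Let $(\chi_i)$ be a smooth, locally finite partition of unity on $U\setminus X$ with compact supports. Let $f_\epsilon=\sum_i(\chi_if)*\rho_i$ on $U\setminus X$, where the $\rho_i$ are mollifiers. Then
\[ \nabla f_\epsilon=\sum_i(\chi_iDf)*\rho_i+\sum_i\big((f\nabla\chi_i)*\rho_i-f\nabla\chi_i\big). \]
As $f$ is continuous, we can take the supports of the $\rho_i$ so small that $f_\epsilon$ is smooth on $U\setminus X$ and
\[ |f_\epsilon-f|\leq\epsilon\min(1,\dist(\cdot,X)),\qquad\int_{U\setminus X}|\nabla f_\epsilon|\,d\Leb_2\leq|Df|(U\setminus X)+\epsilon. \]
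Setting $f_\epsilon=f$ on $U\cap X$ gives a continuous function on $U$, to which Step~3 applies. By the lower semicontinuity of total variation,
\[ |Df|(U)\leq\liminf_{\epsilon\to0}|Df_\epsilon|(U)\leq|Df|(U\setminus X). \]
The reverse inequality is trivial. \qed

\section{Non-removability}
\label{sec:non}

\subsection{Optimality of the exponent}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The set $X$ has Hausdorff dimension $1+\kappa/8>1$ \cite{Bef}. By Frostman's lemma there are $s>1$ and a non-zero measure $\mu$, with compact support in $X$, such that $\mu(B(z,r))\leq r^s$ for all $z$ and $r$. Since $s>1$, the Cauchy transform $f(z)=\int(w-z)^{-1}d\mu(w)$ is continuous on $\C$. It is holomorphic off $X$, and it is not entire because $\ol\partial f=-\pi\mu$. Off $X$, the derivative $f'$ is a constant multiple of the Beurling transform of $\mu$. This operator is of weak type $(1,1)$ \cite[Chapter~4]{AIM}. Applying that bound to mollifications of $\mu$ and passing to the limit gives $\Leb_2(\{|f'|>\lambda\})\lesssim\mu(\C)/\lambda$ for all $\lambda>0$.
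\end{proof}

\subsection{A criterion for non-removability}
Ntalampekos has shown that the Sierpi\'nski gasket \cite{N19}, and more generally the residual set of a packing whose pieces touch in countable sets \cite{N26}, is not $W^{1,2}$-removable. The next lemma is an analog for $p<2$, in which the pieces may touch in sets of dimension less than $2-p$. We prove it by duality.

\begin{lemma}
\label{lem:duality}
Let $p\in(1,2)$, let $Q$ be an open disk, and let $X$ be closed with $\Leb_2(X)=0$. Suppose that $Q\setminus X$ is the disjoint union of at least two non-empty open sets $\Omega_1,\Omega_2,\ldots$, whose diameters tend to $0$ if there are infinitely many. Suppose also that $\CH^{2-p}(\ol{\Omega_i}\cap\ol{\Omega_j})=0$ for $i\neq j$. Then there is a continuous $f\in W^{1,p}(Q\setminus X)$ on $\ol Q$ which is not in $W^{1,p}(Q)$.
\end{lemma}
\begin{proof}
\emph{Step 1. Setup.} Let $q=p/(p-1)$. Let $\CK$ be the set of signed measures $\sigma=\sum_i\sigma_i$ on $\ol Q$ with the following properties: $\sigma_i$ is supported in $\ol{\Omega_i}$, $\sum_i\|\sigma_i\|<\infty$, and there are $c_i\geq0$ with $\sum_ic_i^q\leq1$ such that
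\begin{equation}
\label{eq:dual}
\Big|\int g\,d\sigma_i\Big|\leq c_i\|\nabla g\|_{L^p(\Omega_i)}\quad\text{for all Lipschitz}\quad g.
\end{equation}
The set $\CK$ is convex and contains $0$. Taking $g=1$ shows that each $\sigma_i$ has total mass zero.

Let $T$ be a compact set with $\CH^{2-p}(T)=0$. Cover it by finitely many disks $B(x_k,r_k)$ centered on $T$ with $\sum_kr_k^{2-p}<\epsilon$, and set $g=1\wedge\max_k(2-|\cdot-x_k|/r_k)_+$. As $\epsilon\to0$, we have $\|\nabla g\|_{L^p}\to0$ and $g\to\one_T$ pointwise and boundedly. By~\eqref{eq:dual}, $\sigma_i(T)=0$. By regularity, no $|\sigma_i|$ charges $\ol{\Omega_j}\cap\ol{\Omega_k}$ for $j\neq k$. It follows that
\begin{equation}
\label{eq:singular}
\|\sigma\|=\sum_i\|\sigma_i\|\quad\text{and}\quad\sigma(\ol{\Omega_1})=0\quad\text{for}\quad\sigma\in\CK.
\end{equation}

\step{Step 2. $\CK$ is weak-$*$ closed.} By the Krein--\v Smulian theorem and the separability of $C(\ol Q)$, it suffices to consider a sequence $\sigma^n\in\CK$ with $\|\sigma^n\|\leq R$ which converges to some $\sigma$. By~\eqref{eq:singular}, $\sum_i\|\sigma_i^n\|\leq R$. Along a subsequence we have $\sigma_i^n\to\sigma_i$ weak-$*$ and $c_i^n\to c_i$ for every $i$. The limits satisfy~\eqref{eq:dual}, $\sum_i\|\sigma_i\|\leq R$, and $\sum_ic_i^q\leq1$. For $g\in C(\ol Q)$, as each $\sigma_i^n$ has total mass zero,
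\[ \Big|\sum_{i>N}\int g\,d\sigma_i^n\Big|\leq R\sup_{i>N}\mathrm{osc}(g,\ol{\Omega_i}). \]
The right side tends to $0$ as $N\to\infty$ and does not depend on $n$. Hence $\sigma=\sum_i\sigma_i\in\CK$.

\step{Step 3. Separation.} Let $\nu$ be the difference of the uniform probability measures on closed disks in $\Omega_1$ and $\Omega_2$. By the Poincar\'e inequality, we can multiply $\nu$ by a small positive constant so that $\int f\,d\nu\leq\|\nabla f\|_{L^p(Q)}$ for all $f\in W^{1,p}(Q)$. By~\eqref{eq:singular}, $\nu\notin\CK$. The Hahn--Banach theorem provides $f\in C(\ol Q)$ with
\[ \sup_{\sigma\in\CK}\int f\,d\sigma\leq1<\int f\,d\nu. \]
If $V$ is a smooth vector field with compact support in $Q\setminus X$ and $\|V\|_{L^q}\leq1$, then $\mathrm{div}(V)\,d\Leb_2\in\CK$, with $c_i=\|V\|_{L^q(\Omega_i)}$. Therefore $f\in W^{1,p}(Q\setminus X)$ and $\|\nabla f\|_{L^p(Q\setminus X)}\leq1$. If $f$ were in $W^{1,p}(Q)$, then $\Leb_2(X)=0$ would give $\int f\,d\nu\leq1$, a contradiction.
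\end{proof}

\subsection{Non-simple $\SLE$}
Let $\kappa\in(4,8)$ and let $\eta$ be an $\SLE_\kappa$ in $\h$ from $0$ to $\infty$. We call the components of $\h\setminus\eta$ \emph{bubbles}. There are infinitely many, and each is a bounded component of $\h\setminus\eta([0,t])$ for large $t$ \cite{RS}. The set $\eta\cup\R\cup\{\infty\}$ is a locally connected continuum in the sphere. By \cite[Chapter~VI.2]{Why}, the bubbles thus have locally connected boundaries and their spherical diameters tend to $0$. Miller and Wu \cite[Theorem~1.2 and Remark~5.3]{MW} proved that $\eta$ a.s.\ has no triple points and that its cut set
\[ \{\eta(s):s>0,\ \eta((0,s))\cap\eta((s,\infty))=\emptyset\} \]
a.s.\ has Hausdorff dimension $3-3\kappa/8$.

\begin{lemma}
\label{lem:touching}
Almost surely, $\partial U\cap\partial V\cap\h$ has Hausdorff dimension at most $3-3\kappa/8$ for all distinct bubbles $U$ and $V$.
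\end{lemma}
\begin{proof}
\emph{Step 1. Cut points of initial segments.} For rationals $0<a<b$, let $C_{a,b}$ be empty if $\eta(b)\in\eta([0,a])$. Otherwise, let it consist of the points $\eta(s)$ with $0<s\leq a$ and $\eta([0,s])\cap\eta((s,b])=\emptyset$. In the latter case, $S=f_b^{-1}(\eta([0,a]))$ is a compact subset of $\R\setminus\{0\}$.

An $\SLE_\kappa$ avoids any such $S$ with positive probability. To see this, require the driving function to be very small up to a large time $t$. The curve has then not hit $S$, and $(g_t(S)-W_t)/(2\sqrt t)$ lies in as small a neighborhood of $\{\pm1\}$ as we wish. A small enough neighborhood is avoided with positive probability.

By~\eqref{eq:markov}, given $\eta|_{[0,b]}$ there is thus a positive probability that $\eta([b,\infty))$ misses $\eta([0,a])$, in which case $C_{a,b}$ is contained in the cut set. As $C_{a,b}$ is determined by $\eta|_{[0,b]}$, it a.s.\ has dimension at most $3-3\kappa/8$.

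\step{Step 2. Common boundary points are cut points.} Let $t^*$ be the first time $t$ at which $U$ and $V$ lie in different components of $\h\setminus\eta([0,t])$; it exists because the set of times at which they do not is open. Let $z\in\partial U\cap\partial V\cap\h$ with $z\neq\eta(t^*)$. It suffices to show that $z$ belongs to some $C_{a,b}$.

Choose $t<t^*$ with $z\notin\eta([t,t^*])$, and let $O$ be the component of $\h\setminus\eta([0,t])$ which contains $U$ and $V$. The point $z$ is accessible from both bubbles. So there is a Jordan curve $\Gamma\subseteq O\cup\{z\}$ through $z$ which near $z$ consists of one arc in $U$ and one in $V$. Suppose that $\eta([0,t])$ misses the interior of $\Gamma$. Then $U$ and $V$ can be joined through that interior by a path so close to $z$ that it avoids $\eta([0,t^*])$, which contradicts the definition of $t^*$.

Hence $s=\inf\{u:\eta(u)\text{ is inside }\Gamma\}$ is less than $t$, and $\eta(s)=z$. Up to time $t$ the curve can meet $\Gamma$ only at $z$, which it visits at most twice. So $\eta((s,b])$ is inside $\Gamma$ for some rational $b>s$, and is thus disjoint from $\eta([0,s])$. By continuity, $\eta(b)\notin\eta([0,a])$ for some rational $a\in(s,b)$. Then $z\in C_{a,b}$.
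\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonsimple}]
Suppose first that $1<p<3\kappa/8-1$, so that $p<2$ and $2-p>3-3\kappa/8$. Let $Q$ be a disk with $\ol Q\subseteq\h$ which meets at least two bubbles, and let the $\Omega_i$ be the non-empty intersections of $Q$ with the bubbles. By Lemma~\ref{lem:touching} and~\eqref{eq:onepoint}, the assumptions of Lemma~\ref{lem:duality} hold for $X=\eta$. We obtain a continuous $f\in W^{1,p}(Q\setminus X)$ which is not in $W^{1,p}(Q)$. The same function settles the case of exponent $1$. It belongs to $W^{1,1}(Q\setminus X)$, and if it belonged to $W^{1,1}(Q)$ then its gradient would lie in $L^p(Q)$, since $\Leb_2(X)=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara. \emph{Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.
\bibitem{AIM} K.~Astala, T.~Iwaniec, and G.~Martin. \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}. Princeton University Press, 2009.
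\bibitem{Bef} V.~Beffara. The dimension of the SLE curves. \emph{Ann. Probab.} 36 (2008).
\bibitem{DM} C.~Doherty and J.~Miller. On the Sobolev removability of the graph of one-dimensional Brownian motion. arXiv:2312.07270.
\bibitem{Fal} K.~J. Falconer. Random fractals. \emph{Math. Proc. Cambridge Philos. Soc.} 100 (1986).
\bibitem{FL} L.~S. Field and G.~F. Lawler. Escape probability and transience for SLE. \emph{Electron. J. Probab.} 20 (2015), no.~10.
\bibitem{GNQ} Y.~Gao, P.~Nolin, and W.~Qian. Up-to-constants estimates on four-arm events for simple conformal loop ensemble. arXiv:2504.06202.
\bibitem{GP} E.~Gwynne and J.~Pfeffer. Connectivity properties of the adjacency graph of $\SLE_\kappa$ bubbles for $\kappa\in(4,8)$. \emph{Ann. Probab.} 48 (2020).
\bibitem{HP} N.~Holden and E.~Powell. Conformal welding for critical Liouville quantum gravity. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57 (2021).
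\bibitem{JS} P.~W. Jones and S.~K. Smirnov. Removability theorems for Sobolev functions and quasiconformal maps. \emph{Ark. Mat.} 38 (2000).
\bibitem{KMSreg} K.~Kavvadias, J.~Miller, and L.~Schoug. Regularity of the $\SLE_4$ uniformizing map and the $\SLE_8$ trace. arXiv:2107.03365.
\bibitem{KMS} K.~Kavvadias, J.~Miller, and L.~Schoug. Conformal removability of $\SLE_4$. arXiv:2209.10532.
\bibitem{KMSns} K.~Kavvadias, J.~Miller, and L.~Schoug. Conformal removability of non-simple Schramm--Loewner evolutions. arXiv:2302.10857.
\bibitem{LZ} H.~Liu and Z.~Zhuang. Schramm--Loewner evolution contains a topological Sierpi\'nski carpet when $\kappa$ is close to 8. arXiv:2506.09609.
\bibitem{MW} J.~Miller and H.~Wu. Intersections of SLE paths: the double and cut point dimension of SLE. \emph{Probab. Theory Related Fields} 167 (2017).
\bibitem{N19} D.~Ntalampekos. Non-removability of the Sierpi\'nski gasket. \emph{Invent. Math.} 216 (2019).
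\bibitem{N26} D.~Ntalampekos. CNED sets and Sobolev removability. arXiv:2612.05424.
\bibitem{RS} S.~Rohde and O.~Schramm. Basic properties of SLE. \emph{Ann. of Math.} 161 (2005).
\bibitem{Sch} O.~Schramm. Scaling limits of loop-erased random walks and uniform spanning trees. \emph{Israel J. Math.} 118 (2000).
\bibitem{SW} O.~Schramm and D.~B. Wilson. SLE coordinate changes. \emph{New York J. Math.} 11 (2005).
\bibitem{She} S.~Sheffield. Conformal weldings of random surfaces: SLE and the quantum gravity zipper. \emph{Ann. Probab.} 44 (2016).
\bibitem{Why} G.~T. Whyburn. \emph{Analytic topology}. American Mathematical Society, 1942.
\bibitem{Wil} R.~L. Wilder. \emph{Topology of manifolds}. American Mathematical Society, 1949.
\bibitem{Zhan} D.~Zhan. Reversibility of chordal SLE. \emph{Ann. Probab.} 36 (2008).
\end{thebibliography}

\end{document}
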